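\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Kcal}{\mathcal K}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\1}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dn}[1]{\left\lVert #1\right\rVert_{\diamond}}

\begin{document}
\title[Noncommutative bilinear prime averages]
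{Almost uniform convergence of noncommutative bilinear ergodic averages along the primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\alpha,\beta$ be commuting trace-preserving automorphisms of a semifinite von Neumann algebra $\Ncal$. We prove that the bilinear averages
\[
 \frac1{\pi(N)}\sum_{q\le N,\ q\ \mathrm{prime}}\alpha^q(x)\beta^q(y)
\]
converge bilaterally almost uniformly for $x\in L_{p_1}(\Ncal)$ and $y\in L_{p_2}(\Ncal)$, $2<p_1,p_2<\infty$, and almost uniformly when $x$ is also bounded. The same is true along the integers. No ergodicity is assumed. In contrast with both the linear and the commutative theory, polynomials behave differently from the primes: along $d$-th powers, $d\ge13$, even weak convergence can fail.

The proof uses an operator-valued form of the heat flow recently introduced for the triangular Hilbert transform. From it we obtain a maximal inequality that gains a power of the Gowers norm of a periodic weight, in a norm strong enough to give one-sided convergence. A Bessel-type inequality over prime moduli then reduces the primes to periodic weights.
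\end{abstract}
\maketitle

\section{Introduction}

Chen, Hong and Wang \cite{CHW} began the extension of Bourgain's ergodic theorems for arithmetic sets \cite{Bou89} to von Neumann algebras. For averages of a single operator, the two basic cases are now settled for all $1<p<\infty$. Hong and Wang \cite{HW} treated the primes, and Hong, Li, Ricard and Wang \cite{HLRW} treated polynomials.

The next step in the classical theory is Bourgain's double recurrence theorem \cite{Bou90}, on averages of a product of two orbits. Here noncommutativity affects the statements as well as the proofs. Austin, Eisner and Tao \cite{AET} proved norm convergence for two factors and one ergodic automorphism, but showed that it can fail for three factors. Thus the bilinear case is the only multilinear case in which a general individual ergodic theorem can hold. In this paper we prove such a theorem along the primes, and show that there is none along high powers.

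Let $\Ncal$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$, and let $\alpha,\beta$ be commuting $\tau$-preserving automorphisms. Put
\[
 A_N(x,y):=\frac1{|P_N|}\sum_{q\in P_N}\alpha^q(x)\beta^q(y),
 \qquad P_N:=\{q\le N:q\text{ is prime}\}.
\]
Almost uniform (a.u.) and bilaterally almost uniform (b.a.u.) convergence are recalled in Section~\ref{sec:pre}.

\begin{theorem}\label{thm:main}
Let $2<p_1,p_2<\infty$ and $1/p=1/p_1+1/p_2$. For all $x\in L_{p_1}(\Ncal)$ and $y\in L_{p_2}(\Ncal)$ there is $A(x,y)\in L_p(\Ncal)$ such that
\[
 A_N(x,y)\longrightarrow A(x,y)\qquad\text{b.a.u. and in }L_p(\Ncal).
\]
If moreover $x\in\Ncal$, the convergence is almost uniform. The same assertions hold, with a possibly different limit, for $\frac1N\sum_{n=1}^N\alpha^n(x)\beta^n(y)$.
\end{theorem}

In particular, when $\tau$ is finite, the averages converge a.u. for all $x,y\in\Ncal$. This is the one-sided mode of convergence in Lance's ergodic theorem \cite{Lance}. We do not know whether the condition $p_1,p_2>2$ can be relaxed to $1/p_1+1/p_2<1$.

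To our knowledge, no individual theorem of this generality has appeared for noncommutative bilinear averages, even along the integers. In the commutative setting, norm convergence along the primes is due to Frantzikinakis, Host and Kra \cite{FHK}. Almost everywhere convergence along the primes was obtained by Fornal and Krause \cite{FK} when $\alpha$ and $\beta$ are powers of one transformation, and in \cite{KMTT,MWW} for polynomial iterates of distinct degrees. The commutative case of Theorem~\ref{thm:main} allows two arbitrary commuting transformations.

Primes and polynomials are equally good for linear averages, by \cite{HW,HLRW}, and for norm convergence of commutative multiple averages, by \cite{FHK,Walsh}. Our second theorem shows that this parallel ends here.

\begin{theorem}\label{thm:powers}
For every integer $d\ge13$ there are a von Neumann algebra $\Ncal$ with a normal faithful tracial state, a trace-preserving automorphism $\alpha$ and unitaries $x,y\in\Ncal$ such that
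\[
 \frac1N\sum_{n=1}^N\alpha^{n^d}(x)\,\alpha^{2n^d}(y)
\]
converges neither weakly in $L_2(\Ncal)$ nor b.a.u. The same holds for the averages over $n\in P_N$.
\end{theorem}

As usual, Theorem~\ref{thm:main} is derived from a weighted statement. For $u:\Z\to\R$ write
\[
 z_n:=\alpha^n(x)\beta^n(y),\qquad B_N[u]:=\frac1N\sum_{n=1}^Nu(n)z_n .
\]
Let $\Lambda'(n)=\log n$ for prime $n$, and $\Lambda'(n)=0$ otherwise.

\begin{theorem}\label{thm:weighted}
If $x,y\in L_1(\Ncal)\cap\Ncal$, then $B_N[\Lambda']$ and $B_N[1]$ converge a.u. and in $L_2(\Ncal)$.
\end{theorem}

The analytic part of the proof rests on the method that OpenAI \cite{OAI1,OAI2} introduced for the scalar triangular Hilbert transform, which is related to the Gaussian telescoping of \cite{Durcik,DKST}. The heat flow of the energy $\Tr T^{3/2}$, the mixed trace inequality, the auxiliary one-edge energies, and the treatment of a dual function that jumps with the scale all come from \cite{OAI2}. Lemmas~\ref{lem:trace} and~\ref{lem:energy} are operator-valued variants of estimates in that paper, and we prove them in full.

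Three further ingredients are needed. First, the method applies to a class of test sequences larger than the one dual to the usual maximal norm, and this class detects one-sided convergence (Lemma~\ref{lem:criterion}). Second, a periodic weight can be absorbed into one of the three matrices of the triangular form, which then becomes small in $L_3$. This gives a maximal inequality with a gain in the Gowers norm, at all lengths beyond the period (Proposition~\ref{prop:periodic}). Third, a period at most $N$ only allows us to sieve by primes of size $O(\log N)$. Summation over lacunary $N$ then requires an $L_2$ error $O((\log N)^{-c})$ with $c>1/2$. We obtain $c=5/8$ from Leng's theorem \cite{Leng} and a Bessel-type inequality over prime moduli (Proposition~\ref{prop:approx}).

Section~\ref{sec:pre} contains the convergence criterion and the arithmetic background. Section~\ref{sec:max} treats periodic weights. Theorem~\ref{thm:weighted} is proved in Section~\ref{sec:conv}, Theorem~\ref{thm:main} in Section~\ref{sec:unweighted}, and Theorem~\ref{thm:powers} in Section~\ref{sec:powers}.

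\medskip
{\bf Notation.} We write $X\lesssim Y$ if $X\le CY$, where $C$ depends only on the parameters shown as subscripts or declared fixed. It never depends on $(\Ncal,\tau,\alpha,\beta)$. The letter $q$ denotes a prime, $\E$ an average, $\Z_L=\Z/L\Z$, $[N]=\{1,\dots,N\}$ and $\mathrm e(\theta)=e^{2\pi i\theta}$.

\section{Preliminaries}\label{sec:pre}

\subsection{Noncommutative $L_p$ spaces and almost uniform convergence}
We refer to \cite{JX} for background. Put $\Dcal=L_1(\Ncal)\cap\Ncal$, with norm $\max(\|\cdot\|_1,\|\cdot\|_\infty)$, and let $\B$ be its unit ball. The set $\B$ is closed in $L_2(\Ncal)$, is stable under products and adjoints, and lies in the unit ball of every $L_p(\Ncal)$.

A sequence $(a_N)$ of $\tau$-measurable operators converges \emph{a.u.} to $a$ if for every $\varepsilon>0$ there is a projection $e$ with $\tau(e^\perp)<\varepsilon$ and $\|(a_N-a)e\|_\infty\to0$. It converges \emph{b.a.u.} if the same holds with $e(a_N-a)e$.

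We use Cuculescu's inequality \cite{Cuc}. If $\mathsf E_k$ are the trace-preserving conditional expectations onto an increasing sequence of subalgebras of a finite algebra, $z\ge0$ and $\lambda>0$, then there is a projection $f$ with $\tau(f^\perp)\le\|z\|_1/\lambda$ and $f\mathsf E_k(z)f\le\lambda$ for all $k$.

\subsection{A criterion for almost uniform convergence}
For a bounded family $a=(a_t)_{t\in I}$ in $\Ncal$, $I\subset\R$, define
\[
 \dn a:=\sup\Big|\sum_{k=1}^K\tau(h_ka_{t_k})\Big| .
\]
The supremum is over $K$, over $t_1<\dots<t_K$ in $I$, and over all \emph{tests}, that is, $h_1,\dots,h_K\in\Dcal$ with
\[
 \sum_k\|h_k\|_1\le1,\qquad \max_k\|h_1+\dots+h_k\|_\infty\le1 .
\]
Any sum of consecutive $h_k$ has operator norm at most $2$. Hence
\begin{equation}\label{eq:diamond}
 \dn a\le\sup_t\|a_t\|_\infty,\qquad
 \dn a^2\le2\sum_t\|a_t\|_2^2,\qquad
 \dn{(\1_{t\ge T}a_t)_t}\le2\dn{(a_t)_{t\ge T}} .
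\end{equation}
For a sequence, put
\[
 \osc(a):=\limsup_{T\to\infty}\dn{(a_N-a_T)_{N\ge T}} .
\]
This is a seminorm, and
\begin{equation}\label{eq:osc}
 \osc(a)\le2\dn{(a_N)_{N\ge T}}\qquad\text{for every }T.
\end{equation}
It does not increase if we pass to a subsequence or repeat terms consecutively, because consecutive members of a test can be merged.

Hong and Wang \cite{HW} deduce b.a.u. convergence from the vanishing of tails in $L_2(\Ncal;\ell_\infty)$. The following is a one-sided counterpart.

\begin{lemma}\label{lem:criterion}
If $(a_N)$ is bounded in $\Dcal$ and $\osc(a)=0$, then $(a_N)$ converges in $L_2(\Ncal)$ and a.u.
\end{lemma}

\begin{proof}
Assume $2a_N\in\B$. The one-term test $(a_N-a_T)^*$ shows that $(a_N)$ is Cauchy in $L_2$. Let $a_\infty$ be its limit and $b_N=a_N-a_\infty\in\B$. Then
\[
 \eta_T:=\dn{(b_N)_{N\ge T}}\le\dn{(a_N-a_T)_{N\ge T}}+\|a_T-a_\infty\|_2\longrightarrow0 .
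\]
Fix $0<\lambda\le1$ and $T$ with $4\eta_T<\lambda^4$. Starting from $e_{T-1}=1$, define
\[
 d_N=\1_{(\lambda,\infty)}(|b_Ne_{N-1}|),\qquad e_N=e_{N-1}-d_N .
\]
The $d_N$ are orthogonal projections of finite trace, $\|b_Ne_N\|_\infty\le\lambda$, and $\|b_Nd_N\|_2^2\ge\lambda^2\tau(d_N)$.

Fix $K\ge T$, let all sums run over $T\le N\le K$, and put
\[
 m=\tau(e_K^\perp),\qquad G=\sum_Nd_Nb_N^*,\qquad R=2\lambda^{-2}.
\]
Then $\|GG^*\|_1\le m$. On the finite algebra $e_K^\perp\Ncal e_K^\perp$ the maps
\[
 \mathsf E_N(z)=e_N^\perp ze_N^\perp+\sum_{N<M\le K}d_Mzd_M
\]
are increasing conditional expectations. Apply Cuculescu's inequality to $GG^*$ at height $R^2$, and add $e_K$ to the resulting projection. We get a projection $f$ with
\[
 \tau(f^\perp)\le m/R^2,\qquad \|fe_N^\perp G\|_\infty\le R\quad(T\le N\le K).
\]
The operators $fe_N^\perp G$ are the partial sums of $(fd_Nb_N^*)_N$. So this sequence, divided by $R\max(1,m)$, is a test. Consequently
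\begin{align*}
 \lambda^2m\le\sum_N\tau(d_Nb_N^*b_N)
 &\le\Big|\sum_N\tau(fd_Nb_N^*b_N)\Big|+\sum_N\|f^\perp d_N\|_2\|d_N\|_2\\
 &\le R\max(1,m)\eta_T+m/R .
\end{align*}
Thus $m\le4\lambda^{-4}\eta_T\max(1,m)$, which forces $m\le4\lambda^{-4}\eta_T$. Letting $K\to\infty$, the projection $e=\bigwedge_Ne_N$ satisfies $\tau(e^\perp)\le4\lambda^{-4}\eta_T$ and $\sup_{N\ge T}\|b_Ne\|_\infty\le\lambda$. Now take $\lambda=1/n$, choose $T$ so that $\tau(e^\perp)<2^{-n}\varepsilon$, and intersect the projections over $n$.
\end{proof}

\subsection{Gowers norms and the Cram\'er model}
For a real $L$-periodic function $u$,
\[
 \|u\|_{U^3}^8=\E_{a,b\in\Z_L}\big|\E_{n\in\Z_L}u(n)u(n+a)u(n+b)u(n+a+b)\big|^2 .
\]
For arbitrary real $u$, define $\|u\|_{U^3[N]}^8$ as $N^{-4}$ times the same expression for $u\1_{[N]}$, with sums over $\Z$ in place of averages. This agrees with the usual definition up to constants.

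\begin{lemma}\label{lem:spectral}
Let $x,y\in\B$. For every finitely supported function $K$ on $\Z^2$,
\begin{equation}\label{eq:spectral}
 \Big|\sum_{n,h}K(n,h)\tau(z_n^*z_{n+h})\Big|\le\sum_h\sup_\theta\Big|\sum_nK(n,h)\mathrm e(n\theta)\Big| .
\end{equation}
In particular $\|B_N[u]\|_2\lesssim\|u\|_{U^3[N]}$.
\end{lemma}

\begin{proof}
By traciality, $\tau(z_n^*z_{n+h})=\tau\big((\alpha\beta^{-1})^n(x^*\alpha^h(x))\cdot\beta^h(y)y^*\big)$. Since $\alpha\beta^{-1}$ is unitary on $L_2(\Ncal)$, the spectral theorem gives \eqref{eq:spectral}. For real $v$ supported in $[N]$, Cauchy--Schwarz gives
\[
 \sup_\theta\Big|\sum_nv(n)\mathrm e(n\theta)\Big|^4\le2N\sum_a\Big|\sum_nv(n)v(n+a)\Big|^2 .
\]
Apply this to $v(n)=(u\1_{[N]})(n)(u\1_{[N]})(n+h)$ and use H\"older's inequality in $|h|<N$.
\end{proof}

Let $c_q(n)=q\1_{q\mid n}-1$, and $c_d=\prod_{q\mid d}c_q$ for squarefree $d$. The Cram\'er model of level $w\ge2$ is
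\begin{equation}\label{eq:cramer}
 \Lambda_w(n)=\prod_{q<w}\frac{q}{q-1}\1_{q\nmid n}=\prod_{q<w}\Big(1-\frac{c_q(n)}{q-1}\Big).
\end{equation}
It has mean $1$ and period $\prod_{q<w}q\le4^w$, and $0\le\Lambda_w\lesssim\log w$ by Mertens' theorem. Leng \cite{Leng} proved that the von Mangoldt function $\Lambda$ satisfies
\begin{equation}\label{eq:leng}
 \|\Lambda-\Lambda_Z\|_{U^3[N]}\lesssim_A(\log N)^{-A},\qquad Z=\exp\big((\log N)^{1/10}\big),
\end{equation}
for every $A>0$.

We also need the following standard computation. The differences $u_m=\Lambda_{2^{m+1}}-\Lambda_{2^m}$, $m\ge1$, satisfy
\begin{equation}\label{eq:um}
 \|u_m\|_\infty\lesssim m,\qquad\|u_m\|_{U^3}\lesssim m2^{-m/8}.
\end{equation}
Indeed, write $u_m=\Lambda_{2^m}(\Pi-1)$, where $\Pi$ is the product in \eqref{eq:cramer} over $2^m\le q<2^{m+1}$. The Chinese remainder theorem gives $\|u_m\|_{U^3}\lesssim m\|\Pi-1\|_{U^3}$. The eight forms $n+\omega\cdot h$, $\omega\in\{0,1\}^3$, are pairwise independent modulo $q$. So any $k$ of them are all nonzero with probability $1-k/q+O(q^{-2})$. Each term in the expansion of $\|\Pi-1\|_{U^3}^8$ is therefore $\pm\prod_q(1+O(q^{-2}))=\pm1+O(2^{-m})$, and the signs sum to zero.

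\section{Maximal inequality for periodic weights}\label{sec:max}

Let $g_s(t)=(2\pi s)^{-1/2}e^{-t^2/2s}$. For any other function $\phi$ on $\R$ write $\phi_s(t)=s^{-1/2}\phi(t/\sqrt s)$, and put
\[
 S^\phi_s[u]:=\sum_{n\in\Z}\phi_s(n)u(n)z_n .
\]
Let $\Kcal$ be the space of functions $\phi=Pg_4$, with $P$ a real polynomial, such that $\int t\phi=\int t^2\phi=0$. It is dense in real $L_1(\R)$. Indeed, by completeness of the Hermite functions, a bounded function annihilating $\Kcal$ must equal $at+bt^2$ almost everywhere, and so vanishes.

Throughout this section $x,y\in\B$, the function $u:\Z\to[-1,1]$ is $L$-periodic and nonzero, and $\phi\in\Kcal$ is fixed. Constants depend only on $\phi$.

\begin{proposition}\label{prop:periodic}
We have
\begin{equation}\label{eq:max}
 \dn{(S_s^\phi[u])_{s\ge L^2}}\lesssim\|u\|_{U^3}^{1/3}
\end{equation}
and $\osc\big((S^\phi_{N^2}[u])_N\big)=0$.
\end{proposition}

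Put $\psi=(t\phi)'$, so that $s\,\partial_sS^\phi_s=-\frac12S_s^\psi$. The key estimate is the following.

\begin{proposition}\label{prop:key}
Let $V\ge1$, and let $H:[L^2,\infty)\to\B$ be a step function with finitely many jumps, whose $L_1$ norms sum to at most $V$. Then
\begin{equation}\label{eq:key}
 \int_{L^2}^\infty\big|\tau\big(H(s)S_s^\psi[u]\big)\big|\frac{ds}s\lesssim V^{1/2}\|u\|_{U^3}^{1/3}.
\end{equation}
Moreover, for $h\in\B$ and $s\ge L^2$,
\begin{equation}\label{eq:single}
 |\tau(hS^\phi_s[u])|\lesssim\|u\|_{U^3}^{1/3}.
\end{equation}
\end{proposition}

\begin{proof}[Reduction of Proposition~\ref{prop:periodic} to Proposition~\ref{prop:key}]
We omit $[u]$. Given a test $(h_k)$ at times $s_1<\dots<s_K$, set $H(s)=\sum_{s_k\le s}h_k$. Then
\[
 \sum_k\tau(h_kS^\phi_{s_k})=\tau\big(H(s_K)S^\phi_{s_K}\big)+\frac12\int_{s_1}^{s_K}\tau\big(H(s)S^\psi_s\big)\frac{ds}s ,
\]
and \eqref{eq:max} follows.

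Next let $[t_j,t_j']$, $1\le j\le J$, be disjoint intervals in $[L^2,\infty)$. For a test at times in $[t_j,t_j']$,
\[
 \sum_k\tau\big(h_k(S^\phi_{s_k}-S^\phi_{t_j})\big)=-\int_{t_j}^{t_j'}\tau\big(H(s)S_s^\psi\big)\frac{ds}s,\qquad H(s)=\frac12\sum_{s_k>s}h_k\in\B .
\]
Choose one test in each interval and put $H=0$ elsewhere. Then \eqref{eq:key} applies with $V=J$ and gives
\[
 \sum_{j=1}^J\dn{(S^\phi_s-S^\phi_{t_j})_{t_j\le s\le t_j'}}\lesssim J^{1/2}.
\]
Suppose that $\osc((S^\phi_{N^2})_N)>\delta>0$. Since tests are finite, we could choose arbitrarily many disjoint intervals for which each summand exceeds $\delta$. This is a contradiction.
\end{proof}

The rest of the section proves Proposition~\ref{prop:key}. We work in $\Acal=B(\ell_2(\Z))\bar\otimes\Ncal$, with its natural trace $\Tr$. The index $v$ is taken modulo $3$.

\subsection{A trace inequality}
Given $W_0,W_1,W_2\in L_2(\Acal)\cap\Acal$ and $\sigma_0,\sigma_1,\sigma_2\in\Acal$, put
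\[
 D_v=\int_0^\infty\big\|(W_{v-1}W_{v-1}^*+\rho)^{-1/2}\,W_{v-1}\sigma_vW_v\,(W_v^*W_v+\rho)^{-1/2}\big\|_2^2\,\rho^{1/2}\,d\rho .
\]

\begin{lemma}\label{lem:trace}
We have $|\Tr(\sigma_0W_0\sigma_1W_1\sigma_2W_2)|\lesssim\max_v\|\sigma_v\|_\infty\,(D_0+D_1+D_2)$.
\end{lemma}

\begin{proof}
Write $W^\lambda=W\1_{[0,\lambda]}(|W|)=\1_{[0,\lambda]}(|W^*|)W$ and $X_v^\lambda=W_{v-1}^\lambda\sigma_vW_v^\lambda$. Let $\Theta(\lambda)$ be the trace in the statement with every $W_v$ replaced by $W_v^\lambda$. It is the full trace for large $\lambda$, and it is $O(\lambda)$ as $\lambda\to0$.

The difference $\Theta(\lambda)-\Theta(\lambda/2)$ is a sum of three traces. The $v$-th contains $W_v^\lambda-W_v^{\lambda/2}$, and the other two matrices are cut at $\lambda$ or $\lambda/2$. We have
\[
 W_v^\lambda-W_v^{\lambda/2}=W_v^\lambda YW_v^\lambda,\qquad Y=|W_v|^{-2}\1_{(\lambda/2,\lambda]}(|W_v|)W_v^*,\qquad\|Y\|_\infty\le2/\lambda .
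\]
Lowering the cut of $W_{v-1}$ multiplies $X_v^\lambda$ by a projection on the left. Lowering that of $W_{v+1}$ multiplies $X_{v+1}^\lambda$ by a projection on the right. So the $v$-th trace is at most
\[
 2\lambda^{-1}\|\sigma_{v-1}\|_\infty\|X_v^\lambda\|_2\|X_{v+1}^\lambda\|_2 .
\]
For $\rho\le\lambda^2$, the $L_2$ norm in the definition of $D_v$ is at least $\|X_v^\lambda\|_2/(2\lambda^2)$. Hence $\lambda^{-1}\|X_v^\lambda\|_2^2$ is bounded by a constant times the part of $D_v$ with $\lambda^2/4<\rho\le\lambda^2$. Sum over $\lambda\in2^{\Z}$.
\end{proof}

\subsection{Gaussian localization}
For $H\in\B$ and $r\in\Z_L$, define
\[
 F_0(i,j)=\alpha^{-i}\beta^{-j}(H),\quad
 F_1(j,k)=u(r+j+k)\,\alpha^{j+k}\beta^{-j}(x),\quad
 F_2(k,i)=\alpha^{-i}\beta^{i+k}(y).
\]
If $i\equiv r\pmod L$ and $n=i+j+k$, then
\begin{equation}\label{eq:triangle}
 \tau\big(F_0(i,j)F_1(j,k)F_2(k,i)\big)=u(n)\tau(Hz_n).
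\end{equation}
For $\xi=(\xi_0,\xi_1,\xi_2)\in\R^3$ put $\bar\xi=\xi_0+\xi_1+\xi_2$ and
\[
 m_{0,s}(i)=L\1_{i\equiv r\ (L)}\,g_s(i-\xi_0),\qquad m_{v,s}(i)=g_s(i-\xi_v)\quad(v=1,2).
\]
For $s\ge L^2$, the sum of a translate of $g_s$ over a residue class modulo $L$ is at most $L^{-1}+g_s(0)\le2/L$. In particular each $m_{v,s}$ has total mass at most $2$. Define $W_v\in\Acal$ by
\begin{equation}\label{eq:W}
 W_v(i,j)=m_{v,2s}(i)^{1/2}F_v(i,j)\,m_{v+1,2s}(j)^{1/2}.
\end{equation}
Then $\|W_v\|_p\le2$ for $2\le p\le\infty$.

The matrix carrying the weight is much smaller. Expand $\Tr(W_1W_1^*)^2$ as a sum over $j,j',k,k'$. The trace of the four operator factors has modulus at most $1$ and does not depend on $r$. The average in $r$ of the four factors $u$ depends only on $a=j'-j$ and $b=k'-k$ modulo $L$. Hence
\[
 \E_r\|W_1\|_4^4\le16\,\E_{a,b}\big|\E_nu(n)u(n+a)u(n+b)u(n+a+b)\big|\le16\|u\|_{U^3}^4 .
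\]
Since $\|W\|_3^3\le\|W\|_2\|W\|_4^2$, we obtain
\begin{equation}\label{eq:small}
 \E_r\|W_1\|_3^3\lesssim\|u\|_{U^3}^2\qquad(s\ge L^2).
\end{equation}

Let $\Gamma=\{(a,b,c)\in\Z^3:a+b+c=0\}$. Replacing $(\xi,r)$ by $(\xi+(a,b,c),r+a)$ shifts the matrix indices and applies $\alpha^{-a}\beta^{-b}$ to all entries. All traces below are therefore $\Gamma$-periodic in $\xi$ after averaging in $r$. We write
\[
 \langle\Phi\rangle:=\int_{\R^3/\Gamma}\E_r\Phi\,d\xi,
\]
and note that $\langle g_{2s}(\bar\xi)\rangle=1$.

Let $\gamma$ be $g_1$ or $g_1'$, and put $\sigma_v=\diag_i\big(\gamma_s(i-\xi_v)/g_{2s}(i-\xi_v)\big)$. These operators are uniformly bounded. Using \eqref{eq:triangle} and unfolding the integral, we find for every Schwartz function $\chi$ that
\begin{equation}\label{eq:unfold}
 \big\langle\Tr(\sigma_0W_0\sigma_1W_1\sigma_2W_2)\,\chi_s(\bar\xi)\big\rangle=\tau\big(HS_s^{\gamma*\gamma*\gamma*\chi}[u]\big).
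\end{equation}

\subsection{The energy estimate}
Take $\gamma=g_1'$, and let $H=H(s)$ be as in Proposition~\ref{prop:key}.

\begin{lemma}\label{lem:energy}
Let $0<\varepsilon\le1\le\kappa$, and form $W_v$ and $D_v$ from $\varepsilon F_0$, $\kappa F_1$ and $F_2$. Then, for each $v$,
\[
 \int_{L^2}^\infty\big\langle D_v\,g_{2s}(\bar\xi)\big\rangle\frac{ds}s\lesssim1+\kappa^3\|u\|_{U^3}^2+\varepsilon^2\kappa V .
\]
\end{lemma}

\begin{proof}
By monotone convergence we may restrict the integral defining $D_v$ to a compact interval $I\subset(0,\infty)$, as long as the bounds are uniform in $I$. Put
\[
 f(\lambda)=\int_I\Big(\frac\lambda\rho-\log\Big(1+\frac\lambda\rho\Big)\Big)\rho^{1/2}\,d\rho .
\]
Then $f(0)=0$ and $0\le f'(\lambda)\le\pi\sqrt\lambda$. The map $T\mapsto\Tr f(T)$ is smooth near the positive cone of $L_1\cap L_\infty$. Its Hessian in self-adjoint directions is
\[
 Q_T(X,Y)=\int_I\Tr\big((T+\rho)^{-1}X(T+\rho)^{-1}Y\big)\rho^{1/2}\,d\rho .
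\]
This form is symmetric and positive, and $Q_T(X):=Q_T(X,X)$ decreases when $T$ increases.

\smallskip\noindent\emph{Step 1: the derivative of the energy.}
Fix $v$ and keep $H$ constant. Define $\widetilde W_0,\widetilde W_1,\widetilde W_2$ as in \eqref{eq:W}, but with weights $m_{0,s_0},m_{1,s_1},m_{2,s_2}$ of independent variances. Put
\[
 R=[\,\widetilde W_{v-1}^*\ \ \widetilde W_v\,],\qquad T=R^*R,\qquad A=\widetilde W_v\widetilde W_v^*,\qquad B=\widetilde W_{v-1}^*\widetilde W_{v-1},
\]
and $\Phi=\Tr f(T)=\Tr f(A+B)$. By Gaussian decay, these matrices are smooth functions of the variances and of $\xi$, with values in $L_1\cap L_\infty$. Their derivatives are bounded uniformly in $\xi$.

Write $\partial_j=\partial/\partial\xi_j$, $\dot T=\partial_vT$, $\dot A=\partial_{v+1}A$ and $\dot B=\partial_{v-1}B$. The matrix $T$ is linear in the weight at $v$. The matrix $A$ is linear in the weight at $v+1$ and independent of the weight at $v-1$, and the reverse holds for $B$. As $\partial_sg_s=\frac12g_s''$, the chain rule gives
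\begin{align*}
 2\partial_{s_v}\Phi&=\partial_v^2\Phi-Q_T(\dot T),&
 2\partial_{s_{v+1}}\Phi&=\partial_{v+1}^2\Phi-Q_{A+B}(\dot A),\\
 \partial_{v+1}\partial_{v-1}\Phi&=Q_{A+B}(\dot A,\dot B),&
 2\partial_{s_{v-1}}\Phi&=\partial_{v-1}^2\Phi-Q_{A+B}(\dot B).
\end{align*}
Now set $s_v=s$, $s_{v\pm1}=2s$ and $E(s)=\langle\Phi\,g_{2s}(\bar\xi)\rangle$. Integration by parts on $\R^3/\Gamma$ shows that $\langle\partial_i\partial_j\Phi\,g_{2s}(\bar\xi)\rangle=\langle\Phi\,g_{2s}''(\bar\xi)\rangle$ for all $i,j$. Therefore
\begin{equation}\label{eq:Eprime}
 E'(s)=\Big\langle\Big(\tfrac72Q_{A+B}(\dot A,\dot B)-\tfrac12Q_T(\dot T)-Q_{A+B}(\dot A)-Q_{A+B}(\dot B)\Big)g_{2s}(\bar\xi)\Big\rangle .
\end{equation}
By Cauchy--Schwarz and the monotonicity of $Q$, the inner bracket is at most
\[
 -\tfrac12Q_T(\dot T)+\tfrac34Q_A(\dot A)+\tfrac34Q_B(\dot B).
\]
Let $E_A$ and $E_B$ be the energies obtained by setting $F_{v-1}=0$ and $F_v=0$, respectively. Applied to them, \eqref{eq:Eprime} gives $E_A'\le-\langle Q_A(\dot A)g_{2s}(\bar\xi)\rangle$ and $E_B'\le-\langle Q_B(\dot B)g_{2s}(\bar\xi)\rangle$. So $\mathcal E=E+E_A+E_B$ satisfies
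\[
 \mathcal E'(s)\le-\tfrac12\langle Q_T(\dot T)g_{2s}(\bar\xi)\rangle .
\]

\smallskip\noindent\emph{Step 2: comparison with $D_v$.}
Let $R_0=[\,W_{v-1}^*\ \ W_v\,]$. Since $g_s\le\sqrt2g_{2s}$,
\[
 T\le\sqrt2R_0^*R_0\le3\diag(W_{v-1}W_{v-1}^*,W_v^*W_v).
\]
Also $-\sqrt s\,\dot T=R_0^*\sigma_vR_0$, whose upper right block is $W_{v-1}\sigma_vW_v$. The monotonicity of $Q$ gives $D_v\le9sQ_T(\dot T)$. Thus, between the jumps of $H$,
\begin{equation}\label{eq:diss}
 s^{-1}\langle D_vg_{2s}(\bar\xi)\rangle\le-18\,\mathcal E'(s).
\end{equation}
By \eqref{eq:small} and $f(\lambda)\lesssim\lambda^{3/2}$, we also have
\begin{equation}\label{eq:size}
 0\le\mathcal E(s)\lesssim1+\kappa^3\|u\|_{U^3}^2 .
\end{equation}

\smallskip\noindent\emph{Step 3: the jumps.}
Suppose that $H$ jumps by $h$ at time $s$, and join its two values by a segment in $\B$. Let $R'$ be the derivative of $R$ along this segment. The derivative of $\Phi$ is $2\operatorname{Re}\Tr(R'^*Rf'(T))$. We have
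\[
 Rf'(T)=RYR,\qquad Y=f_1(T)R^*,\qquad f_1(\lambda)=f'(\lambda)/\lambda,\qquad\|Y\|_\infty\le\pi .
\]
So the operator norm of an entry of $Rf'(T)$ is at most $\pi$ times the product of the norms of the corresponding row and column of $R$.

Only the block containing $F_0$ contributes to $R'$. Consider an entry in that block, with row weight $m(i)$ and column weight $m'(j)$. Its row in $R$ has norm $\lesssim\kappa\,m(i)^{1/2}$, and its column has norm $\lesssim\varepsilon\,m'(j)^{1/2}$. The entry of $R'$ has $L_1$ norm $\varepsilon\|h\|_1(m(i)m'(j))^{1/2}$. Summing over $i,j$, we see that $\Phi$ changes by $O(\varepsilon^2\kappa\|h\|_1)$. The same bound holds for the jumps of $E$, $E_A$ and $E_B$.

The jumps of $\mathcal E$ therefore total $O(\varepsilon^2\kappa V)$. Integrating \eqref{eq:diss} and using \eqref{eq:size} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
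Use $\widehat\phi(\theta)=\int\phi(t)e^{-it\theta}dt$. Both $\widehat\phi$ and $\widehat\psi=-\theta\widehat\phi'$ are polynomials times $e^{-2\theta^2}$. By the definition of $\Kcal$, the second polynomial is divisible by $\theta^3$. Hence
\[
 \phi=g_1*g_1*g_1*\chi,\qquad\psi=g_1'*g_1'*g_1'*\widetilde\chi,
\]
where $\chi$ and $\widetilde\chi$ are polynomials times $g_1$. In particular $|\chi|+|\widetilde\chi|\lesssim g_2$.

By \eqref{eq:unfold}, H\"older's inequality and \eqref{eq:small}, the left side of \eqref{eq:single} is $\lesssim\|u\|_{U^3}^{2/3}\le\|u\|_{U^3}^{1/3}$. By \eqref{eq:unfold} and Lemmas~\ref{lem:trace} and~\ref{lem:energy}, the left side of \eqref{eq:key} is
\[
 \lesssim(\varepsilon\kappa)^{-1}\big(1+\kappa^3\|u\|_{U^3}^2+\varepsilon^2\kappa V\big).
\]
Choose $\kappa=\|u\|_{U^3}^{-2/3}$ and $\varepsilon=(\kappa V)^{-1/2}$.
\end{proof}

\section{Almost uniform convergence for the weighted prime averages}\label{sec:conv}

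In this section $x,y\in\B$ and $N$ is large. Let $w(N)$ be the largest power of $2$ not exceeding $(\log N)/50$. The period of $\Lambda_{w(N)}$ is then at most $N^{1/30}$.

\begin{proposition}\label{prop:approx}
We have $\|B_N[\Lambda'-\Lambda_{w(N)}]\|_2\lesssim(\log N)^{-5/8}$.
\end{proposition}

We first deduce Theorem~\ref{thm:weighted}, and then prove the proposition.

\subsection{From the approximation to almost uniform convergence}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
By homogeneity we may take $x,y\in\B$. Let $\phi\in\Kcal$ and $M\ge1$. When $w(N)\ge2^M$,
\[
 S^\phi_{N^2}[\Lambda_{w(N)}]=S^\phi_{N^2}[\Lambda_{2^M}]+\sum_{m\ge M}\1_{w(N)>2^m}\,S^\phi_{N^2}[u_m].
\]
The condition $w(N)>2^m$ defines a half-line, on which $N$ exceeds the period of $u_m$. Proposition~\ref{prop:periodic}, together with \eqref{eq:diamond}, \eqref{eq:osc} and \eqref{eq:um}, gives
\[
 \osc\big(S^\phi_{N^2}[\Lambda_{w(N)}]\big)\lesssim_\phi\sum_{m\ge M}m2^{-m/24}.
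\]
Since $M$ is arbitrary, the left side is zero.

Next,
\[
 \big\|B_N[\Lambda_{w(N)}]-S^\phi_{N^2}[\Lambda_{w(N)}]\big\|_\infty\le\frac1N\sum_{n\in\Z}\Lambda_{w(N)}(n)\,|\1_{(0,1]}-\phi|(n/N).
\]
The right side is an average, over reduced residue classes, of Riemann sums of mesh at most $N^{-29/30}$ for a function of bounded variation. It tends to $\|\1_{(0,1]}-\phi\|_{L_1(\R)}$. Since $\Kcal$ is dense, $\osc(B_N[\Lambda_{w(N)}])=0$. The same approximation with weight $1$ gives $\osc(B_N[1])=0$.

Let $0<\varepsilon<1$ and $\mathbb D_\varepsilon=\{\lfloor(1+\varepsilon)^k\rfloor:k\ge1\}$. The errors in Proposition~\ref{prop:approx} are square summable over $\mathbb D_\varepsilon$. By \eqref{eq:diamond} and \eqref{eq:osc}, the sequence $(B_N[\Lambda'])_{N\in\mathbb D_\varepsilon}$ therefore has $\osc$ equal to zero. Let $N'$ be the largest element of $\mathbb D_\varepsilon$ not exceeding $N$. The prime number theorem gives
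\[
 \limsup_{N\to\infty}\|B_N[\Lambda']-B_{N'}[\Lambda']\|_\infty\lesssim\varepsilon .
\]
Thus $\osc(B_N[\Lambda'])\lesssim\varepsilon$ for every $\varepsilon$. Both $B_N[\Lambda']$ and $B_N[1]$ are bounded in $\Dcal$, so Lemma~\ref{lem:criterion} applies.
\end{proof}

\subsection{A Bessel-type inequality over prime moduli}
Expanding the product shows that $n\mapsto c_q(n)c_q(n+h)$ has Fourier coefficients $b_\theta$, $\theta\in q^{-1}\Z/\Z$, with
\begin{equation}\label{eq:local}
 b_0=c_q(h),\qquad|b_\theta|\le q\1_{q\mid h}+2\quad(\theta\ne0).
\end{equation}

\begin{lemma}\label{lem:bessel}
Let $\Pcal$ be a set of $K\ge1$ primes, with product $L$. Then
\[
 \sum_{q\in\Pcal}\big\|\E_{0\le i,j,k<L}\,c_q(i+j+k)z_{i+j+k}\big\|_2^2\lesssim K^{1/2}.
\]
\end{lemma}

\begin{proof}
Identify $\{0,\dots,L-1\}$ with $\Z_L$. Put $F(j,k)=\alpha^{j+k}\beta^{-j}(x)$ and $G(k,i)=\alpha^{-i}\beta^{i+k}(y)$, so that $z_{i+j+k}=\alpha^i\beta^j(F(j,k)G(k,i))$. By convexity, the $q$-th summand is at most
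\begin{multline*}
 \E_{i,j}\|\E_kc_q(i+j+k)F(j,k)G(k,i)\|_2^2\\
 =\E_{k,k'}\E_{i,j}\,c_q(i+j+k)c_q(i+j+k')\,\tau\big(a_{kk'}(j)a'_{kk'}(i)\big),
\end{multline*}
where $a_{kk'}(j)=F(j,k)^*F(j,k')$ and $a'_{kk'}(i)=G(k',i)G(k,i)^*$.

On $L_2(\Z_L;L_2(\Ncal))$, with normalized measure, let $\Delta_q$ be convolution with $c_q$. It is the projection onto the nonzero frequencies of denominator $q$. These projections are mutually orthogonal.

Expand the product of the two factors $c_q$ in characters of $i+j$ and use \eqref{eq:local}. The zero frequency contributes $\E_{i,j}\|\Delta_q(F(j,\cdot)G(\cdot,i))\|^2$, whose sum over $q$ is at most $1$. The other frequencies contribute at most
\[
 \E_{k,k'}(q\1_{q\mid k-k'}+2)\|\Delta_qa_{kk'}\|\,\|\Delta_qa'_{kk'}\| .
\]
Here the terms with the factor $2$ sum to at most $2$.

For $S\subset\Pcal$, let $\mathfrak b_q(S)\ge0$ be the average of $\|\Delta_qa_{kk'}\|^2$ over the pairs $k,k'$ that are congruent modulo every prime of $S$. Since $a'$ has the same form as $a$, it remains to prove
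\begin{equation}\label{eq:bq}
 \sum_{q\in\Pcal}\mathfrak b_q(\{q\})\le3K^{1/2}.
\end{equation}
For fixed $S$, orthogonality gives $\sum_q\mathfrak b_q(S)\le1$. We show that $\mathfrak b_q$ changes little when a sparse random set is added to $\{q\}$.

Put $v_{jj'}(k)=F(j',k)F(j,k)^*$. By traciality,
\[
 \tau\big(a_{kk'}(j')^*a_{kk'}(j)\big)=\tau\big(v_{jj'}(k')^*v_{jj'}(k)\big).
\]
Hence
\[
 \mathfrak b_q(S)=\E_{j,j'}\,c_q(j-j')\sum_{\theta}\|\widehat{v_{jj'}}(\theta)\|_2^2 ,
\]
where $\theta$ runs over the frequencies whose denominator has all its prime factors in $S$. Let $S$ contain each prime of $\Pcal$ independently with probability $\rho$. A frequency that is not counted for $\{q\}$ is counted for $S\cup\{q\}$ with probability at most $\rho$. Since $\E|c_q|\le2$ and $\|v_{jj'}\|\le1$,
\[
 \mathfrak b_q(\{q\})\le\E_S\mathfrak b_q(S\cup\{q\})+2\rho\le\rho^{-1}\E_S\mathfrak b_q(S)+2\rho .
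\]
Summing over $q$ and taking $\rho=K^{-1/2}$ proves \eqref{eq:bq}.
\end{proof}

\subsection{The approximation estimate}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
Write $w=w(N)$ and $W=\prod_{q<w}q\le N^{1/30}$. Let $\mu$ and $\varphi$ be the M\"obius and Euler functions, and let $\omega(d)$ be the number of prime factors of $d$. Proper prime powers contribute $O(N^{-1/3})$ to $B_N[\Lambda]$. By \eqref{eq:leng} and Lemma~\ref{lem:spectral}, it therefore suffices to treat
\[
 \Lambda_Z-\Lambda_w=\Lambda_w\sum_{d>1}\frac{\mu(d)}{\varphi(d)}c_d .
\]
Here and below $d$ is squarefree with all prime factors in $[w,Z)$.

\smallskip\noindent\emph{Step 1: large moduli.}
We have $|c_d(n)|\le(d,n)$, and for squarefree $\ell$,
\begin{equation}\label{eq:gcd}
 \sum_{n=1}^N(\ell,n)\le2^{\omega(\ell)}N .
\end{equation}
Put $\eta=1/\log Z$. By the triangle inequality, the terms with $d>N^{1/30}$ contribute
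\[
 \lesssim(\log w)N^{-\eta/30}\prod_{q<Z}\Big(1+\frac{2q^\eta}{q-1}\Big)\lesssim(\log N)^{-1}.
\]
For $Q=w,2w,4w,\dots$, let $v_Q$ be the part of $\Lambda_Z-\Lambda_w$ with $Q\le d<2Q$ and $d\le N^{1/30}$.

\smallskip\noindent\emph{Step 2: almost orthogonality.}
Expand $\|B_N[v_Q]\|_2^2$ as a sum over pairs $(d,d')$. We claim that, for every $\varepsilon>0$ and $G\ge1$, the pairs with $(d,d')\le G$ contribute
\begin{equation}\label{eq:orth}
 O_\varepsilon(GQ^{-2+\varepsilon}).
\end{equation}
This contribution is $N^{-2}\sum_{n,h}K(n,h)\tau(z_n^*z_{n+h})$. For fixed $|h|<N$, the function $K(\cdot,h)$ is the restriction to a subinterval of $[N]$ of the trigonometric polynomial
\[
 \Lambda_w(n)\Lambda_w(n+h)\sum_{(d,d')\le G}\frac{\mu(d)\mu(d')}{\varphi(d)\varphi(d')}c_d(n)c_{d'}(n+h).
\]
Its frequencies have denominators at most $D=N^{1/10}$. So there are at most $D^2$ of them, and they are $D^{-2}$-separated. If $M(h)$ is the largest modulus of a coefficient, summing geometric series gives
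\[
 \sup_\theta\Big|\sum_nK(n,h)\mathrm e(n\theta)\Big|\le(N+D^4)M(h)\le2NM(h).
\]

Each frequency is uniquely the sum of a fraction with denominator dividing $W$ and a fraction $\theta$ with denominator $r\le4Q^2$ coprime to $W$. The coefficient factors accordingly, and the first factor is $O((\log w)^2)$. Write $d=\ell e$ and $d'=\ell e'$ with $\ell=(d,d')$. By \eqref{eq:local} and the Chinese remainder theorem, the coefficient of $c_d(n)c_{d'}(n+h)$ at $\theta$ has modulus at most $2^{\omega(\ell)}(\ell,h)$. It vanishes unless $ee'\mid r$, because each $c_q$ has mean zero. The divisor bound and $\varphi(d)\gtrsim_\varepsilon d^{1-\varepsilon}$ now give
\[
 M(h)\lesssim_\varepsilon Q^{-2+\varepsilon}\sum_{\ell\le\min(G,2Q)}\mu^2(\ell)\,(\ell,h).
\]
Sum over $h$, using \eqref{eq:gcd} for $h\ne0$ and $\ell\le N$ for $h=0$. With \eqref{eq:spectral}, this proves \eqref{eq:orth}.

Taking $G=2Q$ gives $\|B_N[v_Q]\|_2\lesssim_\varepsilon Q^{-1/2+\varepsilon}$. Hence
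\begin{equation}\label{eq:largeQ}
 \sum_{Q>w^{3/2}}\|B_N[v_Q]\|_2\lesssim w^{-5/8}.
\end{equation}
If $Q\le w^{3/2}$, then every $d$ in $v_Q$ is less than $w^2$, so it is prime. Taking $G=1$ gives
\begin{equation}\label{eq:smallQ}
 \|B_N[v_Q]\|_2^2\lesssim Q^{-2}\sum_{Q\le q<2Q}\|B_N[\Lambda_wc_q]\|_2^2+Q^{-3/2}.
\end{equation}

\smallskip\noindent\emph{Step 3: the diagonal.}
Let $\Pcal$ be a set of at most $w^{1/2}$ primes in $[w,w^2)$. Its product $L$ is $N^{o(1)}$. For $b\in[N]$ divisible by $L$ and coprime to $W$, put
\[
 Y_{q,b}=\E_{0\le i,j,k<L}\,c_q(i+j+k)\,z_{b+W(i+j+k)} .
\]
Lemma~\ref{lem:bessel}, applied to $\alpha^W,\beta^W,\alpha^b(x),\beta^b(y)$, gives $\sum_{q\in\Pcal}\|Y_{q,b}\|_2^2\lesssim w^{1/4}$.

For $n$ coprime to $W$, the representations $n=b+Wm$ with $L\mid b$ correspond to one class of $m$ modulo $L$, and for these $c_q(m)=c_q(n)$. The sum $i+j+k$ lies in this class with probability $1/L$. Estimating trivially the terms with $n$ within $3WL$ of $0$ or $N$, we obtain in $L_2(\Ncal)$
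\[
 B_N[\Lambda_wc_q]=\frac{WL}{\varphi(W)N}\sum_bY_{q,b}+O(N^{-1/2}).
\]
There are $O(\varphi(W)N/(WL))$ values of $b$. By Minkowski's inequality, $\sum_{q\in\Pcal}\|B_N[\Lambda_wc_q]\|_2^2\lesssim w^{1/4}$.

The primes in $[Q,2Q)$ split into $O(Qw^{-1/2})$ such sets. So \eqref{eq:smallQ} yields $\|B_N[v_Q]\|_2\lesssim Q^{-1/2}w^{-1/8}$ for $w\le Q\le w^{3/2}$. The sum over these $Q$ is $O(w^{-5/8})$. Together with \eqref{eq:largeQ} and $w\ge(\log N)/100$, this completes the proof.
\end{proof}

\section{From weighted to unweighted prime averages}\label{sec:unweighted}

\subsection{The maximal inequality}
Hong and Wang \cite[Theorem~1.1]{HW} proved the following. If $1<r<\infty$ and $z\in L_r(\Ncal)_+$, then the prime averages of $z$ under a trace-preserving automorphism have a common majorant of $L_r$ norm at most $C_r\|z\|_r$.

Let $x\in L_{p_1}(\Ncal)$ and $y\in L_{p_2}(\Ncal)$ with $2<p_1,p_2<\infty$ fixed. We obtain positive $a,b$ with $\|a\|_{p_1}\lesssim\|x\|_{p_1}$, $\|b\|_{p_2}\lesssim\|y\|_{p_2}$ and
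\[
 \E_{q\in P_N}\alpha^q(xx^*)\le a^2,\qquad\E_{q\in P_N}\beta^q(y^*y)\le b^2\qquad(N\ge2).
\]
Viewing $A_N(x,y)$ as a row times a column gives
\begin{equation}\label{eq:factor}
 A_N(x,y)=a\,v_N\,b,\qquad\|v_N\|_\infty\le1 .
\end{equation}
If $x\in\Ncal$, we may instead take $a=\|x\|_\infty1$.

\subsection{Convergence}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the prime number theorem,
\[
 \sum_{q\in P_N}\Big|\frac1{|P_N|}-\frac{\log q}N\Big|\le\Big|1-\frac{|P_N|\log N}N\Big|+\frac1N\sum_{q\in P_N}\log\frac Nq\longrightarrow0 .
\]
So for $x,y\in\Dcal$ we have $A_N(x,y)-B_N[\Lambda']\to0$ in $\Dcal$. By Theorem~\ref{thm:weighted}, $A_N(x,y)$ converges a.u. and in $L_2$. Being bounded in $\Dcal$, it converges in $L_p$ for $1<p<\infty$. H\"older's inequality and density then give an $L_p$ limit $A(x,y)$ for all $x\in L_{p_1}$ and $y\in L_{p_2}$.

For such $x,y$, choose $x_n,y_n\in\Dcal$ within $4^{-n}$ of them in $L_{p_1}$ and $L_{p_2}$. We have
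\[
 A_N(x,y)-A_N(x_n,y_n)=A_N(x-x_n,y)+A_N(x_n,y-y_n).
\]
After moving a scalar between $a$ and $b$, each term on the right has the form \eqref{eq:factor} with $\|a\|_{p_1},\|b\|_{p_2}\lesssim_{x,y}2^{-n}$. Also $\|A(x,y)-A(x_n,y_n)\|_p\lesssim_{x,y}4^{-n}$. Chebyshev's inequality, at heights $2^{-n/2}$ and $2^{-n}$ respectively, gives projections $e_n$ with
\begin{gather*}
 \tau(e_n^\perp)\lesssim_{x,y}2^{-n},\\
 \sup_N\big\|e_n\big(A_N(x,y)-A(x,y)-A_N(x_n,y_n)+A(x_n,y_n)\big)e_n\big\|_\infty\lesssim2^{-n}.
\end{gather*}
Choose $f_n$ with $\tau(f_n^\perp)<2^{-n}$ and $\|(A_N(x_n,y_n)-A(x_n,y_n))f_n\|_\infty\to0$ as $N\to\infty$. The projections $\bigwedge_{n\ge n_0}(e_n\wedge f_n)$, with $n_0$ large, establish b.a.u. convergence.

If $x\in L_{p_1}(\Ncal)\cap\Ncal$, spectral truncation allows us to require $\|x-x_n\|_\infty\le4^{-n}$ as well. We can then take each $a$ to be a scalar of size $O_{x,y}(2^{-n})$. The projection on the left is no longer needed, and the convergence is almost uniform.

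For the averages along the integers, start from $B_N[1]$ and use the maximal ergodic theorem of Junge and Xu \cite{JX} in place of \cite{HW}.
\end{proof}

\section{Divergence along powers}\label{sec:powers}

A set $S\subset\Z$ is a \emph{Sidon set} if $n_1+n_2=n_3+n_4$ in $S$ implies $\{n_1,n_2\}=\{n_3,n_4\}$. The following construction is modelled on the group-theoretic examples of \cite{AET}.

\begin{lemma}\label{lem:sidon}
For every Sidon set $S$ there are a von Neumann algebra with a normal faithful tracial state $\tau$, a trace-preserving automorphism $\alpha$ and unitaries $h,x,y$ such that
\[
 \tau\big(h\,\alpha^n(x)\,\alpha^{2n}(y)\big)=\1_S(n)\qquad(n\in\Z).
\]
\end{lemma}

\begin{proof}
Let $G$ be the group with generators $h_m,x_m,y_m$, $m\in\Z$, and relations
\[
 h_mx_{m+n}y_{m+2n}=1\qquad(m\in\Z,\ n\in S).
\]
The shift of the indices induces an automorphism $\alpha$ of the group von Neumann algebra. Take $h,x,y$ to be the unitaries corresponding to $h_0,x_0,y_0$. We must show that $h_0x_ny_{2n}=1$ implies $n\in S$.

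Make every face of the presentation complex a unit equilateral triangle. The link of the vertex is a disjoint union of three bipartite graphs on $\Z\sqcup\Z$. In each of them $m$ is joined to $m+n$, or to $m+2n$, for $n\in S$. These graphs are simple, and they have no $4$-cycles because $S$ is a Sidon set. Every cycle in the link thus has length at least $6\cdot\pi/3=2\pi$. By the link condition and the Cartan--Hadamard theorem \cite[II.5.6 and II.4.1]{BH}, the universal cover is $\mathrm{CAT}(0)$, and its edges are geodesics.

If $h_0x_ny_{2n}=1$, this word lifts to a geodesic triangle with unit sides. Its angle between $h_0$ and $x_n$ is at most $\pi/3$. The corresponding vertices of the link are therefore adjacent, which means that $n\in S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
Consider the positive solutions of $n_1^d+n_2^d=n_3^d+n_4^d$ with $\{n_1,n_2\}\ne\{n_3,n_4\}$ and $\gcd(n_1,n_2,n_3,n_4)=1$. Heath-Brown \cite[Theorem~13]{HB} showed that the number of these with $\max_in_i\le X$ is
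\[
 O_{d,\varepsilon}\big(X^{3/\sqrt d+2/(d-1)+\varepsilon}\big).
\]
For $d\ge13$ this is $O(X^{1-c})$ with some $c>0$. Let $\mathcal B$ be the set of the maxima of these solutions. Then $1\notin\mathcal B$ and $\sum_{b\in\mathcal B}1/b<\infty$.

Let $\mathcal R$ be the set of positive integers with no divisor in $\mathcal B$. It has density at least $\prod_{b\in\mathcal B}(1-1/b)>0$. This follows from the Heilbronn--Rohrbach inequality \cite{Hall} for finite subsets of $\mathcal B$, since the multiples of the elements $b>X$ have upper density at most $\sum_{b>X}1/b$. The set $\mathcal R$ also has relative density one in the primes.

The largest entry of any nontrivial positive solution has a divisor in $\mathcal B$. Hence
\[
 S=\big\{n^d:\ n\in\mathcal R,\ (2k)!<n\le(2k+1)!\text{ for some }k\ge1\big\}
\]
is a Sidon set. Apply Lemma~\ref{lem:sidon}, and pair the averages in the theorem with $h$. We obtain the averages of $\1_S(n^d)$ over $[N]$ or over $P_N$. These tend to zero along $N=(2k)!$ and stay bounded below along $N=(2k+1)!$. So there is no weak limit. The averages are contractions in a finite algebra, where b.a.u. convergence of a bounded sequence implies convergence in $L_2$. So there is no b.a.u. limit either.
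\end{proof}

\begin{remark}
Theorem~\ref{thm:main} also has no analogue for three factors, for the reason found in \cite{AET}. Given any signs $\epsilon(n)$, a twisted group algebra of $\bigoplus\Z_2$ contains self-adjoint unitaries $x_i,y_j$ with $x_iy_j=\epsilon(i-j)y_jx_i$, and carries the shift $\alpha$. Then $\alpha^q(x_0)\,y_0\,\alpha^q(x_0)=\epsilon(q)y_0$, and the prime averages diverge for suitable $\epsilon$. We do not know what happens in Theorem~\ref{thm:powers} for $2\le d\le12$.
\end{remark}

\end{document}
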